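# Local Galois pseudodeformation rings are flat, reduced and Gorenstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F/\mathbb Q_p$ be a finite extension. For every $p$, every dimension and every residual pseudorepresentation of $G_F$, we prove that the universal pseudodeformation ring is $p$-torsion free, reduced and Gorenstein, and embeds in the framed deformation ring. Its irreducible components and their special fibres are normal. The universal Cayley–Hamilton algebra is a maximal Cohen–Macaulay module and embeds in a matrix algebra.

## 1. Introduction

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$. Let $\Gamma$ be a profinite group satisfying Mazur's finiteness condition at $p$. Fix a continuous representation
$$\bar\rho=\bigoplus_i\rho_i^{\oplus m_i}:\Gamma\to \mathrm{GL}_d(k),$$
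where the $\rho_i$ are distinct and absolutely irreducible, $\dim\rho_i=d_i$, and $m_i\ge1$. We consider:

* $R^\square$, the framed deformation ring of $\bar\rho$;
* $R$, the universal deformation ring of the pseudorepresentation of $\bar\rho$ (a determinant in the sense of [Ch]), with universal determinant $D$;
* $E$, the largest quotient of $R[[\Gamma]]$ satisfying the Cayley–Hamilton identity for $D$;
* $A^{\rm gen}$, the $R$-algebra of generic matrices, which represents $R$-algebra maps $f:E\to M_d(B)$ with $\det\circ f=D$.

Suppose $\Gamma=G_F$, with $[F:\mathbb Q_p]=n$ and $\mathcal O[1/p]$ containing the Galois closure of $F$. Then $R$ is an algebra over the deformation ring $Z\cong\mathcal O[\mu][[y_0,\dots,y_n]]$ of the character $\det\bar\rho$, where $\mu=\mu_{p^\infty}(F)$. For a character $\theta:\mu\to\mathcal O^\times$ and a lift $\psi:G_F\to\mathcal O^\times$ of $\det\bar\rho$, put
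$$R^\theta=R\otimes_{\mathcal O[\mu],\theta}\mathcal O,\qquad R^\psi=R\otimes_{Z,\psi}\mathcal O .$$
We use the same superscripts for other $Z$-algebras.

### Previous results

The framed ring is well understood. We use the following theorem as an input.

**Theorem** (Böckle–Iyengar–Paškūnas [BIP, §1]). *For $\Gamma=G_F$, the ring $R^\square$ is a reduced complete intersection of dimension $1+d^2+nd^2$, flat over $Z$. The rings $R^{\square,\theta}$, $R^{\square,\theta}/\varpi$, $R^{\square,\psi}$ and $R^{\square,\psi}/\varpi$ are normal domains.*

The general results on $R$ do not see $p$-torsion nilpotents.

* Böckle–Juschka [BJ] proved that $R/\varpi$ is equidimensional of dimension $nd^2+1$.
* $R[1/p]$ is normal, by Paškūnas–Tung [PT, Theorem A.1] together with [BIP]. Paškūnas–Quast [PQ] determine the dimension for general reductive groups, and prove normality of the reduced generic fibre.
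* Wang-Erickson [WE, Theorem A] proved that $R\to(A^{\rm gen})^{\mathrm{GL}_d}$ is a finite universal homeomorphism, and an isomorphism after inverting $p$. Building on [BC], he proved that it is an isomorphism if all $m_i=1$. In that case flatness and normality descend from [BIP].
* This map need not be injective in general: Luo [Luo] gives a counterexample with $\Gamma$ finite.
* For $\mathrm{GL}_2$ over $\mathbb Q_p$, much more is known through explicit equations; see [JNW] for $p\ge5$ and [Dow] for $p=3$.

We determine the integral structure without any restriction.

**Theorem A.** *Let $\Gamma=G_F$, with $p$, $F$, $d$ and $\bar\rho$ arbitrary.*

1. *We have $R=(A^{\rm gen})^{\mathrm{GL}_d}$ and $E=M_d(A^{\rm gen})^{\mathrm{GL}_d}$, and both $A^{\rm gen}$ and $M_d(A^{\rm gen})$ have no higher $\mathrm{GL}_d$-cohomology. The maps $R\to R^\square$ and $E\to M_d(R^\square)$ are injective.*
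2. *$R$ is Gorenstein, and $E$ is a maximal Cohen–Macaulay $R$-module.*
3. *$R$ and $E$ are flat over $Z$, hence over $\mathcal O$, and $R$ is reduced.*
4. *$R^\theta$, $R^\theta/\varpi$, $R^\psi$ and $R^\psi/\varpi$ are normal Gorenstein domains. The base change of $E$ to each of them is maximal Cohen–Macaulay.*

To my knowledge, when $\bar\rho$ has multiplicities even the $\mathcal O$-flatness of $R$ was known only in special cases. The Cohen–Macaulay property was not known in general even without multiplicities.

Parts (1) and (2) follow from a criterion for arbitrary $\Gamma$. Put
$$a_{ij}=\dim H^1(\Gamma,\mathrm{Hom}(\rho_i,\rho_j)),\quad b_{ij}=\dim H^2(\Gamma,\mathrm{Hom}(\rho_i,\rho_j)),\quad n_{ij}=a_{ij}-b_{ij}-\delta_{ij}.$$

**Theorem B.** *Assume that the $b_{ij}$ are finite and that $R^\square$ has the expected dimension:*
$$\dim R^\square=1+d^2+\sum n_{ij}m_im_j.\tag{CI}$$
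*Then statement (1) of Theorem A holds for $\Gamma$. If also $n_{ij}=n_{ji}>0$ for all $i,j$, then statement (2) holds.*

Thus under (CI) the universal pseudorepresentation comes from a true representation over a larger ring. This answers the embedding problem of [BC, Ch] positively for these pseudorepresentations.

### Method and credit

The starting point is the idea of Paškūnas–Tung [PT, Appendix A]: use the finiteness of $E$ and the generic matrices to descend properties from $R^\square$ to $R$ and $E$. They invert $p$, which makes taking invariants exact. We carry out the descent over $\mathcal O$.

Section 4 replaces exactness by a good filtration argument, in the spirit of Fargues–Scholze's treatment of the case $\ell\ne p$ [FS, §VIII.5]. Section 6 uses the finiteness of Cayley–Hamilton algebras to construct a projective scheme over $R$, and applies Grothendieck duality. This scheme is a noncommutative Hilbert scheme (see [ER]). The weight estimates adapt those of Van den Bergh [VdB], Teleman [Te] and Halpern-Leistner [HL].

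## 2. Tools

Unadorned tensor products are over $\mathcal O$. For a determinant $D$, write $D(1+tx)=\sum\sigma_l(x)t^l$. Let $\mathrm{Det}(B)$ be the ring representing $d$-dimensional determinants of an $\mathcal O$-algebra $B$. The functor $\mathrm{Det}$ preserves surjections. We use these results.

**(D1)** A determinant factors through its Cayley–Hamilton quotient. Over an algebraically closed field, it comes from a representation [Ch, §1.17, Theorem 2.12].

**(D2)** If $\Pi$ is a free $\mathcal O$-algebra on finitely many generators, then $\mathrm{Det}(\Pi)$ is a finitely generated subalgebra of a polynomial ring over $\mathcal O$. This is due to Donkin, Zubkov and Vaccarino; see [Ch, Theorem 1.15, Proposition 2.38].

**(D3)** A finitely generated Cayley–Hamilton algebra over a noetherian ring is a finite module. The algebra $E$ is finite over $R$, and $\mathcal O[[\Gamma]]\to E$ is continuous [WE, Propositions 2.13, 3.6].

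Put $M_i=\mathcal O^{m_i}$ and $G=\prod\mathrm{GL}(M_i)$, a group scheme over $\mathcal O$. For a finite quiver $Q$ on the set of indices $i$, put
$$V=\bigoplus_{x:i\to j}\mathrm{Hom}(M_i,M_j).$$
Call a $G$-module *good* if it is a direct sum of finite free $\mathcal O$-modules having good filtrations.

**(I1)** The ring $\mathcal O[V]^G$ is finitely generated, and $(\mathcal O[V]\otimes N)^G$ is finite over it if $N$ is finite over $\mathcal O$. For a surjection of commutative $G$-algebras, every invariant has a power that lifts to an invariant [Se, FvdK].

**(I2)** Good modules have no higher cohomology, and tensor products of good modules are good [Ja, II.4 and II.B]. The modules $M_i$ and $M_i^*$ are good. So is $\mathcal O[V]$, by the Cauchy filtration [ABW].

**(I3)** The ring $\mathcal O[V]^G$ is generated by the coefficients $\sigma_l(c)$ of the characteristic polynomials of oriented cycles $c$ [Don].

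Donkin proves (I3) over algebraically closed fields. It follows over $\mathcal O$ by Nakayama's lemma in each degree. Adding an arrow $j\to i$ and taking the invariants linear in it gives:

**(I4)** The module $(\mathcal O[V]\otimes\mathrm{Hom}(M_i,M_j))^G$ is spanned over $\mathcal O[V]^G$ by the paths from $i$ to $j$.

Now let $B$ be $\mathcal O[[\Gamma]]$ or a finitely generated $\mathcal O$-algebra, with a representation $\bar\rho:B\to M_d(k)$. Put $\widehat B=\varprojlim B/\mathfrak a$, where $\mathfrak a$ runs over the (open) ideals of finite index that contain a power of $\ker\bar\rho$.

**Lemma 2.1.** *Let $D'$ be a deformation of $\det\circ\bar\rho$ to an artinian local $\mathcal O$-algebra $C$ with residue field $k$. The map from $B$ to the Cayley–Hamilton quotient for $D'$ factors through some $B/\mathfrak a$ as above. Hence so does $D'$.*

*Proof.* By (D3), the image $B'$ of $B$ in that quotient is finite, and $\bar\rho$ factors through $B'$. Let $e\in B'$ be idempotent. The polynomial $g(t)=D'(1-e+te)$ satisfies $g(tt')=g(t)g(t')$ and $g(1)=1$. Since $C$ is local, $g$ is a power of $t$. Therefore
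$$D'(1+te)=(1+t)^{\operatorname{rank}\bar\rho(e)}.\tag{2.1}$$
If $\bar\rho(e)=0$, the Cayley–Hamilton identity gives $e=e^d=0$. An ideal of a finite ring containing no nonzero idempotent is nilpotent, so $\ker\bar\rho$ is nilpotent in $B'$. ∎

For a profinite algebra with a given $\bar\rho$, write $R(-)$ for the universal ring of those deformations of $\det\circ\bar\rho$ that factor through finite discrete quotients. By the lemma, $R=R(\widehat{\mathcal O[[\Gamma]]})$. For finitely generated $B$, the ring $R(\widehat B)$ is a completed local ring of $\mathrm{Det}(B)$. Dividing an algebra by a closed ideal inside $\ker\bar\rho$ imposes a closed condition on determinants, so it replaces $R(-)$ by a quotient.

## 3. Quivers without relations

Let $S=\prod M_{d_i}(\mathcal O)$, and let $e_i$ be the $(1,1)$ matrix unit of the $i$-th factor. Write $\mathcal O^d=\bigoplus\mathcal O^{d_i}\otimes M_i$. This gives the *standard* representation $S\to M_d(\mathcal O)$, whose centralizer in $\mathrm{GL}_d$ is $G$. We write $\mathfrak{gl}_d$ for $M_d(\mathcal O)$ as a $G$-module; it is good.

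Let $T_0$ be freely generated over $S$ by one element $x=e_jxe_i$ for each arrow $x:i\to j$ of $Q$. Let $T$ be its completion at the ideal $\mathfrak j$ generated by $\varpi$ and the arrows. There is a tautological representation $T_0\to M_d(\mathcal O[V])^G$. Let $\bar\rho$ be its reduction at $\mathfrak m=(\varpi,V^*)$. The kernel of $\bar\rho$ is $\mathfrak j$, so $T=\widehat{T_0}$.

Put $R_0=\mathcal O[V]^G$. Let $\widetilde R$ be its completion at $\mathfrak m\cap R_0$, and set
$$\widetilde A=\mathcal O[V]\otimes_{R_0}\widetilde R .$$
By flat base change, $\widetilde A^G=\widetilde R$, and $H^{>0}(G,\widetilde A\otimes N)=0$ for good $N$. The $\mathfrak m$-adic completion of $\widetilde A$ is the power series ring $\mathcal O[[V]]$. Since $M_d(\mathcal O[V])^G$ is a finite graded $R_0$-module, the tautological representation extends continuously to
$$T\to M_d(\widetilde A)^G.\tag{3.1}$$

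**Lemma 3.1.** *Every proper $G$-stable ideal $J$ of $\widetilde A$ lies in $\mathfrak m\widetilde A$. A finite $G$-equivariant $\widetilde A$-module that vanishes at $\mathfrak m$ is zero. The ring $\widetilde A/J$ embeds in its $\mathfrak m$-adic completion.*

*Proof.* If $J\not\subset\mathfrak m\widetilde A$, then $\widetilde A$ surjects onto $\widetilde A/J\times k$. By (I1), the idempotent $(0,1)$ lifts to $\widetilde R$. The lift lies in $J$ and is a unit of the local ring $\widetilde R$, a contradiction.

For the second assertion, apply the first to the annihilator. For the third, apply the second to $\bigcap_l\mathfrak m^l(\widetilde A/J)$. This intersection is $G$-stable because $\mathcal O[G]$ is $\mathcal O$-free. ∎

**Proposition 3.2.** *The determinant of (3.1) induces an isomorphism $R(T)\cong\widetilde R$.*

*Proof.* By (I3), the map $\mathrm{Det}(T_0)\to R_0$ is surjective. It suffices to show that its kernel maps to zero in the completion $R(T)$.

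Choose a surjection $\Pi\to T_0$ from a finitely generated free algebra. The kernel of $\widehat\Pi\to T$ is pro-nilpotent, so the matrix units of $S$ lift to $\widehat\Pi$. Lift each arrow to the corresponding $e_j\widehat\Pi e_i$. This defines a continuous section $T\to\widehat\Pi$, so $R(T)$ is a retract of $R(\widehat\Pi)$. By (D2) and excellence, $R(\widehat\Pi)$ is reduced and $\mathcal O$-flat. Hence so is $R(T)$, and its $\overline{\mathbb Q}_p$-points separate its elements.

By (D1), each such point gives the determinant of a representation of $T_0$. By (2.1), $e_i$ has rank $m_i$ in that representation. The representation is therefore conjugate to a point of $V(\overline{\mathbb Q}_p)$. So the corresponding map $\mathrm{Det}(T_0)\to\overline{\mathbb Q}_p$ factors through $R_0$. ∎

## 4. Complete intersections

Choose finitely many *relations* $r_\gamma\in e_{j(\gamma)}\mathfrak je_{i(\gamma)}\subset T$. Let $K$ be the closed two-sided ideal they generate, and put $\Lambda=T/K$. Set
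$$U=\bigoplus_\gamma\mathrm{Hom}(M_{i(\gamma)},M_{j(\gamma)}),\qquad W=U^*.$$
The matrix entries of the $r_\gamma$ define a $G$-map $r:W\to\widetilde A$. Let $I$ be the ideal generated by its image, and put $A=\widetilde A/I$.

*In this section we assume that these entries form a regular sequence in $\mathcal O[[V]]$.* By Lemma 3.1, the Koszul complex $\widetilde A\otimes\bigwedge^\bullet W$ is then a resolution of $A$.

Exterior powers of $W$ need not be good. The next lemma is the substitute.

**Lemma 4.1.** *Let $N$ be good. Let $C_\bullet$ be a complex of $G$-modules, exact in positive degrees, with $C_q\cong\widetilde A\otimes\bigwedge^qW\otimes N$. Then $H_0(C_\bullet)$ has no higher cohomology, and $C_0^G\to H_0(C_\bullet)^G$ is surjective.*

*Proof.* For $q\ge1$ there is an exact sequence
$$0\to\textstyle\bigwedge^qW\to\bigwedge^{q-1}W\otimes \mathrm{Sym}^1W\to\cdots\to \mathrm{Sym}^qW\to0 .$$
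The symmetric powers are good by (I2), since $U$ is the representation space of a quiver. Induction on $q$, for all good $N$ at once, gives
$$H^l\bigl(G,\widetilde A\otimes\textstyle\bigwedge^qW\otimes N\bigr)=0\quad\text{for } l\ge\max(q,1).$$
For $q\ge1$, let $B_q$ be the image of $C_q\to C_{q-1}$. Descending induction with $0\to B_{q+1}\to C_q\to B_q\to0$ gives $H^l(G,B_q)=0$ for $l\ge q$. Thus $B_1$ has no higher cohomology, and both claims follow. ∎

**Proposition 4.2.** *For good $N$, we have $H^{>0}(G,A\otimes N)=0$, and $(\widetilde A\otimes N)^G\to(A\otimes N)^G$ is surjective. The representation $\Lambda\to M_d(A)^G$ induces an isomorphism $R(\Lambda)\cong A^G$.*

*Proof.* The first sentence is Lemma 4.1 for the Koszul complex. With Proposition 3.2, it gives surjections
$$\widetilde R\to R(\Lambda)\to A^G=\widetilde R/I^G.$$
We must show that $I^G$ maps to zero in $R(\Lambda)$.

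Put $B=\widetilde A\otimes\mathrm{Sym}\,W$ and $B_+=\widetilde A\otimes\mathrm{Sym}^{>0}W$. Let $u:B\to\widetilde A$ be the substitution $w\mapsto r(w)$. The Koszul complex $B\otimes\bigwedge^\bullet W$ on the elements $w-r(w)$ resolves $\widetilde A$ through $u$. Its quotient by the subcomplex $B_+\otimes\bigwedge^\bullet W$ is the Koszul complex on $-r$, which resolves $A$. Hence $B_+\otimes\bigwedge^\bullet W$ resolves $I$. Lemma 4.1 gives
$$I^G=u(B_+^G).$$

Apply (I3) to the quiver obtained from $Q$ by adding one arrow for each relation. The ideal $B_+^G$ of $B^G$ is generated by the $\sigma_l(c)$, where $l\ge1$ and $c$ is a cycle containing a new arrow. Substituting the relations for the new arrows turns $c$ into an element $c'\in K$, and $u(\sigma_l(c))=\sigma_l(c')$. This vanishes in $R(\Lambda)$. ∎

## 5. Profinite groups: the first part of Theorem B

Put $\Lambda=\widehat{\mathcal O[[\Gamma]]}$, so that $R=R(\Lambda)$. Let $\mathfrak r$ be its radical. Then $\Lambda/\mathfrak r=S/\varpi$.

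**Lemma 5.1.** *There is a presentation $\Lambda=T/K$ with $a_{ij}$ arrows and $b_{ij}$ relations from $i$ to $j$.*

*Proof.* This is the noncommutative form of Mazur's obstruction argument. Lift matrix units to get $S\to\Lambda$. The space $e_j\bigl(\mathfrak r/\overline{\varpi\Lambda+\mathfrak r^2}\bigr)e_i$ is dual to $H^1(\Gamma,\mathrm{Hom}(\rho_i,\rho_j))$. Lifting bases gives a surjection $T\to\Lambda$ with kernel $K\subset\varpi T+\mathfrak j^2$.

Let $\xi:K\to\mathrm{Hom}(\rho_i,\rho_j)$ be a continuous $T$-bimodule map. Pushing out along $\xi$ gives a square-zero extension $T_\xi\to\Lambda$. The obstruction to lifting $\Gamma\to\Lambda^\times$ to $T_\xi^\times$ is a class in $H^2(\Gamma,\mathrm{Hom}(\rho_i,\rho_j))$, and it is linear in $\xi$.

Suppose that $\xi\ne0$ and this class vanishes. The target of $\xi$ is a simple bimodule, so $T_\xi=T/\ker\xi$. A lift of $\Gamma$ extends to a continuous section $\Lambda\to T_\xi$. The section is surjective modulo $(\varpi,\mathfrak j^2)$, hence surjective. Then $T_\xi\to\Lambda$ is injective, a contradiction.

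Consequently $\dim_k e_j\bigl(K/\overline{\mathfrak jK+K\mathfrak j}\bigr)e_i\le b_{ij}$. Topological Nakayama gives the relations. We add zero relations if necessary. ∎

Form $A$ from this presentation, and let $\widehat A$ be its $\mathfrak m$-adic completion. Then $\widehat A$ represents the lifts $\Lambda\to M_d(C)$ of $\bar\rho$ that are standard on $S$.

Every lift is conjugate to one of these under $1+M_d(\mathfrak m_C)$, and the centralizer of $S$ is $G$. Choose an $\mathcal O$-complement $\mathfrak c$ to $\mathrm{Lie}\,G$ in $M_d(\mathcal O)$. Every lift is then uniquely of the form $(1+c)\rho(1+c)^{-1}$, with $c\in\mathfrak c\otimes\mathfrak m_C$ and $\rho$ standard on $S$. Hence, as $R$-algebras,
$$R^\square\cong\widehat A[[t_1,\dots,t_{d^2-\sum m_i^2}]].\tag{5.1}$$

*Assume (CI) from now on.* By (5.1), $\dim\widehat A=1+\operatorname{rk}V-\operatorname{rk}U$. So the entries of the relations form a regular sequence, and Proposition 4.2 gives $R=A^G$.

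By Lemma 2.1, the map $\mathcal O[[\Gamma]]\to E$ factors through $\Lambda$. The image of $\Lambda$ spans $E$ over $R$, since its span is closed and dense. The Cayley–Hamilton theorem gives an $R$-algebra map $\iota:E\to M_d(A)^G$.

**Proposition 5.2.** *The map $\iota$ is an isomorphism.*

*Proof.* It is surjective by Proposition 4.2 and (I4). For injectivity, we realize elements of $E$ as traces on a larger algebra.

Add to $Q$ one arrow $y_{ij}:i\to j$ for each ordered pair $(i,j)$, keeping the same relations. Denote the resulting rings by $\Lambda'$ and $A'$. The entries of the relations are still a regular sequence, so $R(\Lambda')\to A'$ is injective by Proposition 4.2.

For $a\in E$, put
$$a^\sharp=\sum_{l=0}^{d-1}(-1)^{d-1-l}\sigma_l(a)a^{d-1-l}.$$
Then $aa^\sharp=a^\sharp a=D(a)$. Evaluating $(ab)^\sharp\,ab\,b^\sharp a^\sharp$ in two ways gives
$$D(a)D(b)\bigl((ab)^\sharp-b^\sharp a^\sharp\bigr)=0.$$
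Replace $a,b$ by $a+t,b+t$, cancel the monic polynomial $D(a+t)D(b+t)$, and set $t=0$. We get $(ab)^\sharp=b^\sharp a^\sharp$. These identities hold after any extension of scalars.

Let $B=E\oplus(E\otimes_RE)$ be the square-zero extension with bimodule structure $a(b\otimes c)a'=ab\otimes ca'$. Let $C=R\oplus E\epsilon$ be the commutative square-zero extension of $R$ by the $R$-module $E$. Define $\tau:E\otimes_RE\to E$ by $\tau(b\otimes c)=cb$, so that $\tau(ax)=\tau(xa)$. The formula
$$D'(a+x)=D(a)+\tau(a^\sharp x)\epsilon$$
defines a polynomial law $B\to C$, homogeneous of degree $d$. It is multiplicative because
$$\tau\bigl((ab)^\sharp(xb+ay)\bigr)=D(b)\tau(a^\sharp x)+D(a)\tau(b^\sharp y).$$
Its trace on $x\in E\otimes_RE$ is $\tau(x)\epsilon$.

Extend $\Lambda\to E$ to a continuous map $\Lambda'\to B$ by $y_{ij}\mapsto e_j\otimes e_i$. Pulling back $D'$ gives an $R$-algebra map $R(\Lambda')\to C$.

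Now let $z\in e_i(\ker\iota)e_j$. Write $z=\sum c_lz_l$ with $c_l\in R$ and $z_l\in e_i\Lambda e_j$, and put
$$\zeta=\sum c_l\,\sigma_1(z_ly_{ij})\in R(\Lambda').$$
The image of $\zeta$ in $A'$ is $\operatorname{tr}(\iota(z)y_{ij})=0$, so $\zeta=0$. Its image in $C$ is $z\epsilon$, so $z=0$. Using the matrix units of $S$, we conclude that $\ker\iota=0$. ∎

It remains to compare $A$ with $A^{\rm gen}$. Let $B$ be a commutative $R$-algebra, and let $f:E\to M_d(B)$ be a $B$-point of $A^{\rm gen}$. By (2.1), $f(e_i)$ has rank $m_i$. So, Zariski locally, $f$ is conjugate to a map that is standard on $S$.

Suppose $f$ is standard on $S$. The arrows define a map $\mathcal O[V]\to B$. By (I3), it agrees on $R_0$ with $\widetilde R\to R\to B$, so we get a map $\widetilde A\to B$. By (I4), the induced map $M_d(\widetilde A)^G\to M_d(B)$ equals the composite
$$M_d(\widetilde A)^G\to M_d(A)^G=E\xrightarrow{f}M_d(B).$$
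It therefore kills the relations. Thus the standard maps $f$ correspond exactly to the $R$-algebra maps $A\to B$. We obtain an equivalence of stacks, compatible with the tautological bundles:
$$[\operatorname{Spec}A^{\rm gen}/\mathrm{GL}_d]\cong[\operatorname{Spec}A/G].$$

Propositions 4.2 and 5.2 now give the assertions about invariants and cohomology. The injectivity assertions follow from (5.1) and the inclusion $A\subset\widehat A$ of Lemma 3.1. This proves the first part of Theorem B.

## 6. Duality: the second part of Theorem B

Assume now also that $n_{ij}=n_{ji}>0$.

### 6.1. A projective scheme

Put
$$\Phi=\bigoplus M_i,\qquad s=\sum m_i,\qquad \delta=\det\Phi^*,\qquad Y=V\times\Phi .$$
A point of $Y$ is a representation of $Q$ with a marked vector $\varphi_i$ at each vertex. Let $Y_t\subset Y$ be the open set where these vectors generate a subrepresentation of total dimension at least $t$. Thus $Y_1=V\times(\Phi\smallsetminus0)$, and on $Y_s$ the vectors generate everything.

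**Lemma 6.1.** *The stack $\mathcal H=[Y_s/G]$ is a scheme, smooth over $\mathcal O$ and projective over $R_0$.*

*Proof.* By (I1) and (I4), the $R_0$-module $C_j=(\mathcal O[V]\otimes\mathrm{Hom}(\Phi,M_j))^G$ is finite, and is spanned by the paths ending at $j$.

A $B$-point of $\mathcal H$ gives a map $R_0\to B$. Evaluation at the marked vectors gives locally free quotients of the $C_j\otimes_{R_0}B$, of ranks $m_j$. These satisfy two closed conditions:

* the kernels are preserved by the arrows;
* each cycle acts on the quotients with the characteristic polynomial prescribed by $R_0\to B$.

Conversely, such quotients form a representation of $Q$ generated by the images of the trivial paths. By (I3) and (I4), the two constructions are mutually inverse. So $\mathcal H$ is a closed subscheme of a product of Grassmannians of finite $R_0$-modules. It is smooth because $Y_s\to\mathcal H$ is a $G$-torsor. ∎

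An equivariant $\mathcal O[V]$-module defines a quasi-coherent sheaf on $\mathcal H$, by pullback to $Y_s$ and descent. We denote the sheaf by the same letter.

Call an equivariant $A$-module *admissible* if it has an equivariant left resolution, possibly infinite, by finite direct sums of copies of $A$.

**Proposition 6.2.** *Let $N$ be $\mathcal O$ or $\mathfrak{gl}_d$.*

(a) *For admissible $\mathcal F$, we have $H^l(\mathcal H,\mathcal F\otimes N)\cong H^l(G,\mathcal F\otimes N)$.*

(b) *We have $H^l(\mathcal H,A\otimes N\otimes\delta)\cong H^{l-s+1}(G,A\otimes N)$, except possibly when $s=2$ and $N=\mathfrak{gl}_d$. In that case the left side vanishes for $l\ge2$.*

*These isomorphisms are $\widetilde R$-linear.*

*Proof.* Take $\nu=0$ in (a). Take $\nu=1$ and $\mathcal F=A$ in (b). Let $\mathcal G$ be the pullback of $\mathcal F\otimes N\otimes\delta^\nu$ to $Y$.

*Step 1: cohomology on $Y_1$.* The scalars in $G$ act trivially on $\mathcal F\otimes N$, and $G$-cohomology sees only scalar weight zero. The weight zero part of $R\Gamma(\Phi\smallsetminus0,\mathcal O_\Phi)\otimes\delta^\nu$ is the cohomology of the structure sheaf ($\nu=0$) or the canonical sheaf ($\nu=1$) of $\mathbb P^{s-1}$. Hence
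$$H^l([Y_1/G],\mathcal G)=H^{l-\nu(s-1)}(G,\mathcal F\otimes N).\tag{6.1}$$
We compare $Y_1$ with $Y_s$ using local cohomology.

*Step 2: the strata.* For $0<t<s$, the set $Y_t\smallsetminus Y_{t+1}$ is a disjoint union of closed subsets $\Sigma_\alpha$ of $Y_t$. Here $\alpha$ is the dimension vector of the generated subrepresentation, and $|\alpha|:=\sum\alpha_i=t$.

Fix $\alpha$, put $\beta=m-\alpha$, and write $M_i=M_i'\oplus M_i''$ with ranks $\alpha_i$ and $\beta_i$. Let $P\subset G$ be the stabilizer of $M'=\bigoplus M_i'$. Let $X\subset Y$ be the linear subspace where the arrows preserve $M'$ and the marked vectors lie in $M'$. Let $X^\circ\subset X$ be the open set where they generate $M'$.

Give $\Sigma=\Sigma_\alpha$ the scheme structure of a Fitting stratum: it is the locus where the quotient by the generated subrepresentation is locally free of rank $\beta$. Comparing functors of points gives $\Sigma=G\times^PX^\circ$. So $\Sigma$ is smooth over $\mathcal O$, and its normal bundle $\mathcal N$ in $Y$ fits into an exact sequence
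$$0\to(\mathrm{Lie}\,G/\mathrm{Lie}\,P)\otimes\mathcal O_{X^\circ}\to(Y/X)\otimes\mathcal O_{X^\circ}\to\mathcal N|_{X^\circ}\to0.\tag{6.2}$$
Put
$$b=\sum b_{ij}\alpha_i\beta_j,\qquad \kappa=\sum n_{ij}\alpha_i\beta_j\ \ge\ |\alpha||\beta| .$$
The codimension of $\Sigma$ is
$$c=\sum a_{ij}\alpha_i\beta_j+|\beta|-\sum\alpha_i\beta_i=\kappa+b+|\beta|.$$

*Step 3: a vanishing criterion.* Let $\lambda$ be the cocharacter of $G$ with weight $0$ on $M'$ and weight $-1$ on $M''$. From now on, weights refer to $\lambda$.

The ring $\mathcal O[X]$ has weights $\le0$. The set $X^\circ$ is covered by principal open subsets of $X$ defined by functions of weight zero, namely products of minors of vectors obtained by applying paths to the $\varphi_i$. Say that a $P$-equivariant quasi-coherent sheaf on $X^\circ$ *has weights $\le w$* if its sections on these open sets do. This property passes to subquotients. By the Čech complex, it also passes to cohomology groups.

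The cocharacter $\lambda$ is central in the Levi subgroup of $P$. The augmentation ideal of the coordinate ring of the unipotent radical has negative weights. The normalized Hochschild complex and the Hochschild–Serre spectral sequence therefore give:

(V1) A sheaf with negative weights has no cohomology on $[X^\circ/P]=[\Sigma/G]$.

If $s=2$, then $X^\circ$ is affine and the Levi subgroup is a torus. In that case the same argument gives:

(V2) If $s=2$, a sheaf with weights $\le0$ has no higher cohomology on $[\Sigma/G]$.

*Step 4: weights of local cohomology.* The module $W$ has weights in $\{-1,0,1\}$, and weight $1$ has multiplicity $b$. So $\bigwedge^qW$ has weights $\le\min(q,b)$. The Koszul complex is a flat resolution of $A$ over $\mathcal O[V]$. Hence
$$\mathrm{Tor}_q^{\mathcal O[Y]}(\mathcal O[X],\mathcal F\otimes\mathcal O[\Phi])\ \text{ has weights }\le\min(q,b)\tag{6.3}$$
when $\mathcal F=A$. The spectral sequence of a resolution extends (6.3) to all admissible $\mathcal F$.

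Since $\Sigma$ is regularly immersed,
$$\mathcal Ext^l(\mathcal O_\Sigma,\mathcal G)\cong\mathcal Tor_{c-l}(\mathcal O_\Sigma,\mathcal G)\otimes\det\mathcal N .$$
Locally on $G/P$, the scheme $\Sigma$ is a product with $X^\circ$, and equivariant sheaves are pulled back from $X^\circ$. So restriction to $X^\circ$ turns $\mathcal Tor_q(\mathcal O_\Sigma,\mathcal G)$ into $\mathcal Tor_q(\mathcal O_{X^\circ},\mathcal G)$.

By (6.2), $\det\mathcal N|_{X^\circ}$ is generated in weight $-c$. The character $\delta$ has weight $|\beta|$. The weights of $N$ are at most $w$, where $w=0$ for $N=\mathcal O$ and $w=1$ for $N=\mathfrak{gl}_d$. Therefore $\mathcal Ext^l(\mathcal O_\Sigma,\mathcal G)|_{X^\circ}$ has weights at most
$$\min(c-l,b)-c+w+\nu|\beta|\;=\;w+\nu|\beta|-\max(l,\kappa+|\beta|).\tag{6.4}$$

Let $\mathcal I$ be the ideal of $\Sigma$ in $Y_t$. The $l$-th local cohomology sheaf of $\mathcal G$ along $\Sigma$ is $\varinjlim_j\mathcal Ext^l(\mathcal O_{Y_t}/\mathcal I^j,\mathcal G)$. Each term has a finite filtration by subquotients of the sheaves
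$$\mathcal Ext^l(\mathcal O_\Sigma,\mathcal G)\otimes(\mathcal I^u/\mathcal I^{u+1})^\vee .$$
By (6.2), the second factor has weights $\le0$. So all these subquotients satisfy the bound (6.4).

*Step 5: conclusion.* If $\nu=0$, then (6.4) is at most $1-\kappa-|\beta|<0$. If $\nu=1$, it is at most $w-\kappa\le w-|\alpha||\beta|$, which is negative unless $w=1$ and $s=2$.

Outside this exceptional case, (V1) shows that the equivariant cohomology of $\mathcal G$ with supports in each stratum vanishes. So $\mathcal G$ has the same cohomology on $[Y_1/G]$ and on $\mathcal H$, and (6.1) gives the result.

In the exceptional case, (6.4) is at most $2-\max(l,2)$. By (V1) and (V2), cohomology with supports in $Y_1\smallsetminus Y_2$ vanishes in degrees $\ge3$. By (6.1) and Proposition 4.2, cohomology on $[Y_1/G]$ vanishes in degrees $\ge2$. The long exact sequence gives the claim. ∎

### 6.2. Grothendieck duality

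Let $\mathcal H_A\subset\mathcal H\times_{R_0}\widetilde R$ be the zero scheme of the relations, with projection $\pi:\mathcal H_A\to\operatorname{Spec}\widetilde R$. The map $\pi$ is projective. Since the Koszul complex is exact, $\mathcal H_A$ is regularly immersed with normal bundle $U$. For a finite free $G$-module $N'$, we have $R\Gamma(\mathcal H_A,N')=R\Gamma(\mathcal H,A\otimes N')$.

Because $\det\mathrm{Lie}\,G$ is trivial, the canonical bundle of $\mathcal H/\mathcal O$ is $\det V^*\otimes\delta$. The characters $\det\mathrm{Hom}(M_i,M_j)$ and $\det\mathrm{Hom}(M_j,M_i)$ are mutually inverse, and $a_{ij}-b_{ij}$ is symmetric. Hence $\det V\cong\det U$.

Let $\Omega$ be the dualizing complex of $\widetilde R$ obtained by base change from the relative dualizing complex of $R_0/\mathcal O$. Flat base change and adjunction give
$$\pi^!\Omega\cong(\det V^*\otimes\delta\otimes\det U)[h]\cong\delta[h]$$
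for some integer $h$. For the self-dual modules $N=\mathcal O$ and $N=\mathfrak{gl}_d$, Grothendieck duality [Ha] reads
$$R\mathrm{Hom}_{\widetilde R}\bigl(R\Gamma(\mathcal H_A,N),\Omega\bigr)\cong R\Gamma(\mathcal H_A,N\otimes\delta)[h].\tag{6.5}$$

Take $N=\mathcal O$. By Propositions 4.2 and 6.2, formula (6.5) becomes
$$R\mathrm{Hom}_{\widetilde R}(R,\Omega)\cong R[h-s+1].$$
Since $R$ is a quotient of $\widetilde R$, the left side is a dualizing complex for $R$. Thus $R$ is Gorenstein.

Take $N=\mathfrak{gl}_d$. Then $R\Gamma(\mathcal H_A,N)=E$ by Propositions 4.2, 5.2 and 6.2(a). So (6.5) gives
$$\mathrm{Ext}^l_R(E,R)\cong H^{l+s-1}(\mathcal H_A,\mathfrak{gl}_d\otimes\delta).$$
This vanishes for $l>0$, by Propositions 6.2(b) and 4.2. Over a Gorenstein local ring, this means that $E$ is maximal Cohen–Macaulay. Theorem B is proved. ∎

## 7. Proof of Theorem A

Let $\Gamma=G_F$. Tate's Euler characteristic formula gives $n_{ij}=nd_id_j$. So (CI) holds by [BIP], and Theorem B gives (1) and (2).

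**Flatness.** Let $L$ be a finite $Z$-module. By [BIP] and (5.1), $\widehat A$ is flat over $Z$. So the finite equivariant $A$-module $\mathrm{Tor}_1^Z(A,L)$ vanishes at $\mathfrak m$, and it is zero by Lemma 3.1. Thus $A$ is flat over $Z$, and $A\otimes_ZL$ is admissible.

Let $N$ be $\mathcal O$ or $\mathfrak{gl}_d$, and put $h^l(L)=H^l(G,(A\otimes N)\otimes_ZL)$. The scheme $\mathcal H$ is quasi-compact and separated. By Proposition 6.2(a), there is therefore an integer $l_0$, *independent of $L$*, such that $h^l(L)=0$ for $l>l_0$.

Choose an exact sequence $0\to L'\to Z^a\to L\to0$. Proposition 4.2 gives $h^l(L)\cong h^{l+1}(L')$ for $l\ge1$. Iterating, we get $h^l(L)=0$ for all $l\ge1$. Hence $h^0$ is exact, and a presentation of $L$ gives
$$(A\otimes N)^G\otimes_ZL\cong\bigl((A\otimes N)\otimes_ZL\bigr)^G.\tag{7.1}$$
It follows that $R$ and $E$ are flat over $Z$.

**Normality.** Let $Z'$ be one of $Z^\theta$, $Z^\theta/\varpi$, $Z^\psi=\mathcal O$ and $k$. Put $A'=A\otimes_ZZ'$. By [BIP] and (5.1), the completion of $A'$ at $\mathfrak m$ is a normal domain. So $A'_{\mathfrak m}$ is normal, and $A'$ is a domain by Lemma 3.1.

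The non-normal locus of $A'$ is closed, by excellence. Its radical ideal is $G$-stable, because $G$ is smooth. The locus does not contain $\mathfrak m$, so it is empty by Lemma 3.1. Thus $A'$ is a normal domain, and so is $(A')^G$. By (7.1), the latter ring is $R\otimes_ZZ'$.

**Reducedness.** The ring $\mathcal O[\mu]$ embeds in $\prod_\theta\mathcal O$, and $R$ is flat over it. So $R$ embeds in the product of domains $\prod_\theta R^\theta$. This completes (3).

**Depth.** The map $Z\to R$ is flat and local, and $R$ is Gorenstein. So $R\otimes_Zk$ is Gorenstein. Each $Z'$ is regular, so $R\otimes_ZZ'$ is Gorenstein as well [Ma, Theorem 23.4].

Since $E$ is $Z$-flat and $Z$ is Cohen–Macaulay, the depth formula [Ma, Theorem 23.3] shows that $E\otimes_Zk$ is maximal Cohen–Macaulay. The same formula then applies to $E\otimes_ZZ'$. This proves (4). ∎

## 8. Consequences and limits

**Corollary 8.1.** *Let $\Gamma=G_F$. An element of $R$ or $E$ that vanishes on every crystalline lift of $\bar\rho$ is zero.*

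*Proof.* Crystalline points are Zariski dense in $\operatorname{Spec}R^\square[1/p]$ by [BIP2], and $R^\square$ is reduced and $\mathcal O$-flat. Apply Theorem A(1). ∎

The case $F=\mathbb Q_p$, $d=2$ also gives the two isomorphisms expected in [PT, §1.2], for all primes including $2$.

**Corollary 8.2.** *Let $\mathfrak B$ be the block of locally finite representations of $\mathrm{GL}_2(\mathbb Q_p)$ with central character $\zeta$ attached to $\bar\rho$. Put $\psi=\zeta\varepsilon$, where $\varepsilon$ is the cyclotomic character. Then the map from $R^\psi$ to the centre $Z_{\mathfrak B}$ is an isomorphism. In [PT, Theorem 1.4], the Cayley–Hamilton algebra equals its maximal torsion-free quotient.*

*Proof.* By [PT, Theorems 1.3, 1.4 and Corollary 1.5], the ring $Z_{\mathfrak B}$ is $\mathcal O$-flat and finite over $R^\psi$, and the two rings agree after inverting $p$. Since $R^\psi$ is an $\mathcal O$-flat normal domain, they are equal. The last assertion follows from Theorem A(3). ∎

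"Gorenstein" cannot be improved to "complete intersection". Suppose $\mu_p\not\subset F$ and $\bar\rho=\chi_1\oplus\chi_2$, where $\chi_1/\chi_2$ is neither trivial nor the mod $p$ cyclotomic character or its inverse. Then all $b_{ij}$ vanish and $a_{12}=a_{21}=n$. By Proposition 3.2, $R$ is a power series ring over the completed coordinate ring of the $n\times n$ matrices of rank at most one. This is not a complete intersection for $n\ge3$.

Theorem B also applies to the Galois group of a totally imaginary number field $F'$ with ramification restricted to a finite set containing the places above $p$. There $n_{ij}=\tfrac12[F':\mathbb Q]d_id_j$. The conclusions in that setting are conditional on (CI), which we do not prove.
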